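\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\C{\mathbb{C}}\def\FF{\mathbb{F}}
\def\le{\leqslant}\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\OO{\mathcal{O}}\def\hh{\mathfrak{H}}
\def\fa{\mathfrak{a}}\def\fn{\mathfrak{n}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\def\sm#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[A lower bound for the rank of Heegner points]{A combinatorial lower bound\\ for the rank of Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Heegner points of discriminant $D$ on $X_0(N)$ generate a
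group of rank at least $|D|^{1/4-\eps}$ in each non-zero quotient of the
Jacobian, for every large $|D|$, and that as many class group twists of a
newform have non-zero central derivative or central value. The proof counts
the subset sums of a chain of points in the cusp, and uses no subconvex bound
for Rankin--Selberg $L$-functions.
\end{abstract}
\maketitle

\section{An improvement of a lower bound for the rank}

We show that the exponent in the following result \cite{T} can be taken to be
any number less than $1/4$.

\begin{theorem}[Templier]\label{T1}
There is an absolute constant $\delta>0$ such that, for every elliptic curve
$E/\Q$ of conductor $N$, we have
\[ \rank E(H)>|D|^{\delta} \]
for all fundamental discriminants $D<0$ which satisfy the Heegner condition
and have $|D|$ sufficiently large.
\end{theorem}

\noindent Here $H$ is the Hilbert class field of $K=\Q(\sqrt D)$, and the
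\emph{Heegner condition} asks that the primes dividing $N$ split in $K$. We
identify $G=\Gal(H/K)$ with the class group, whose order is
$h=|D|^{1/2+o(1)}$. The conjecture of Birch and Swinnerton-Dyer predicts that
the rank is at least $h$, and one would like to know how close the $h$ Heegner
points of discriminant $D$ come to being independent.

Templier's proof follows a method of Michel and Venkatesh \cite{MV}. A lower
bound for the average of the central derivatives of the twists of $E$ by the
characters of $G$ is compared with a subconvex bound $O(|D|^{1/2-\delta})$ for
each of them. The exponent used in \cite{T} is Michel's $\delta=1/1057$
\cite{M}. Stronger subconvex bounds have since been found (see \cite{HY}), but
even a bound of Weyl strength would give only $\delta=1/6$ in this way.

We will prove the following. Throughout the paper $\eps>0$ is arbitrary, and
``$|D|$ large'' means large in terms of $\eps$ and of the data other than $D$.

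\begin{theorem}\label{T2}
Let $f$ be a newform of weight $2$ on $\Gamma_0(N)$, and let $D<0$ be an odd
fundamental discriminant satisfying the Heegner condition. For $|D|$ large we
have
\[ \#\{\chi\in\widehat G\mid L'(f,\chi,1)\ne0\}\;\ge\;|D|^{1/4-\eps}\;. \]
\end{theorem}

\noindent Here $L(f,\chi,s)$ is the Rankin--Selberg convolution of $f$ with the
theta series of $\chi$. No assumption is made on the structure of the class
group or on the splitting of primes not dividing $N$.

Theorem~\ref{T2} will come from a statement about the points themselves, in
which $D$ need be neither odd nor fundamental. For any discriminant $D<0$, let
$\OO\subset K\subset\C$ be the order of discriminant $D$, let $H$ be its ring
class field, and put $G=\Gal(H/K)$. Suppose that $\OO$ has an invertible ideal
$\fn$ with $\OO/\fn\cong\Z/N\Z$, as it does under the Heegner condition. The
\emph{Heegner points} attached to $(\OO,\fn)$ are the points of $X_0(N)$ given
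by the isogenies $\C/\fa\fn\to\C/\fa$, where $\fa$ is an invertible fractional
ideal. They are defined over $H$ and form a single orbit under $G$ \cite{G}.

\begin{theorem}\label{T3}
Let $\pi:X_0(N)\to A$ be a non-constant morphism over $\Q$ to an abelian
variety, with $\pi(\infty)=0$. For $|D|$ large, the images under $\pi$ of the
Heegner points attached to $(\OO,\fn)$ generate a subgroup of $A(H)$ of rank at
least $|D|^{1/4-\eps}$.
\end{theorem}

\noindent Taking for $\pi$ a modular parametrization of $E$ gives
Theorem~\ref{T1} for every $\delta<1/4$.

To obtain Theorem~\ref{T2}, let $x$ be a Heegner point, and let $x_{f,\chi}$ be
the $(f,\chi)$-isotypic component of the class of $(x)-(\infty)$ in
$J_0(N)(H)\otimes\C$. By the Gross--Zagier formula \cite[Theorem I.6.3]{GZ},
$L'(f,\chi,1)$ is a non-zero multiple of the N\'eron--Tate height of
$x_{f,\chi}$. The set in Theorem~\ref{T2} is therefore
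$S_f=\{\chi\mid x_{f,\chi}\ne0\}$. Letting $\Aut(\C)$ act on the factor $\C$,
we see that $|S_{f'}|=|S_f|$ for each Galois conjugate $f'$ of $f$. If $A$ is
the quotient of $J_0(N)$ attached to $f$, the rank in Theorem~\ref{T3} equals
$|\bigcup_{f'}S_{f'}|$. This is at most $|S_f|\dim A$, and Theorem~\ref{T2}
follows.

The method applies also to central values. Let $D<-4$ be fundamental. For an
even integer $w>0$, let $\Psi_w$ be the set of homomorphisms $\psi$ from the
fractional ideals of $K$ to $\C^\times$ such that $\psi(\lambda\OO)=\lambda^w$
for all $\lambda\in K^\times$. It consists of the $h$ twists of any one of its
elements by the class group characters. We write $L(f,\psi,s)$ for the
convolution of $f$ with the newform
$\theta_\psi=\sum_{\fa\subset\OO}\psi(\fa)q^{N(\fa)}$ of weight $w+1$. If $f$
has weight $k$, its center of symmetry is $s=(k+w)/2$.

\begin{theorem}\label{T4}
Let $f$ be a newform of even weight $k$ on $\Gamma_0(N)$, let $w\ge k$ be
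even, and let $D<0$ be an odd fundamental discriminant satisfying the Heegner
condition. For $|D|$ large we have
\[ \#\big\{\psi\in\Psi_w\;\big|\; L\big(f,\psi,\tfrac{k+w}2\big)\ne0\big\}
   \;\ge\;|D|^{1/4-\eps}\;. \]
\end{theorem}

\noindent A lower bound by a small power of $|D|$ was obtained in this setting
by Nordentoft \cite{N} for squarefree $N$, again from subconvexity. His
exponent for $N=1$ is $1/1058$.

Our starting point was the refinement by Popa and Zagier \cite{PZ} of the
Kronecker--Hurwitz class number relation, where CM points are counted by
following upper triangular matrices and positions in the fundamental domain.
We look at the same data in order to bound the rank of the points instead of
their number, although no result of \cite{PZ} is needed. The idea of proving
independence by means of Heegner points high in the cusp is due to Michel and
Venkatesh \cite[\S4]{MV}. Their argument needs an unproved hypothesis on small
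split primes, and gives $\delta=1/10$ under the Lindel\"of hypothesis (see
\cite[\S1.3]{T}). The use of Galois conjugation of characters in non-vanishing
problems goes back to Rohrlich \cite{R}. Unlike that method, ours does not need
any Galois orbit to be large.

Theorems~\ref{T3} and~\ref{T4} are proved in Section~\ref{S3} by estimating in
two ways the number of subset sums of $m$ Heegner points. If few characters
contribute, there are few such sums. On the other hand, in Section~\ref{S2} we
find a chain of about $|D|^{1/4}$ points for which all $2^m$ sums are different.

\section{A chain of Heegner points in the cusp}\label{S2}

Write $\fn=\Z N+\Z\frac{-\beta+\sqrt D}2$, where $\beta^2\equiv D\pmod{4N}$.
Let $\xi$ be the Kronecker symbol $\big(\frac{4N^2D}{\cdot}\big)$, a real
non-principal character modulo $Q=4N^2|D|$. We call a positive integer $a$
\emph{admissible} if $\xi(p)=1$ for every prime $p\mid a$. Such an integer is
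prime to $2ND$. By Hensel's lemma and the Chinese remainder theorem we can
choose an integer $b$ with
\[ b\equiv\beta\pmod{2N},\qquad b^2\equiv D\pmod{4Na}\;. \]
We then have the invertible ideals
\begin{equation}\label{ideal}
 \fa=\Z\,\frac{-b+\sqrt D}2+\Z\,a\;,\qquad
 \fa\fn=\fa\cap\fn=\Z\,\frac{-b+\sqrt D}2+\Z\,Na\;,
\end{equation}
and the Heegner point $\C/\fa\fn\to\C/\fa$ is represented in the upper
half-plane $\hh$ by
\[ z(a)=\frac{-b+\sqrt D}{2Na}\;,\qquad \Im z(a)=\frac{\sqrt{|D|}}{2Na}\;. \]
Thus $z(a)$ is the image of $z(1)$ under an integral matrix $\sm1*0a$.

\begin{theorem}\label{T5}
For $|D|$ large there are admissible integers $a_1,\dots,a_m$, with
$m\ge|D|^{1/4-\eps}$, such that the imaginary parts $y_i$ of the points
$z_i=z(a_i)$ satisfy
\begin{equation}\label{chain}
 y_1\ge|D|^{1/5},\qquad y_{i+1}\ge y_i+1\quad(1\le i<m)\;.
\end{equation}
\end{theorem}

\noindent Note that \eqref{chain} forces the $a_i$ to be distinct and less than
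$|D|$. In particular $m<|D|$.

\begin{remark*}
The exponent in Theorem~\ref{T5} is optimal. At most $|D|^{1/4}$ of the $a_i$
are at most $|D|^{1/4}$, and the others give $y_i<|D|^{1/4}$. So the method
stops at the square root of the expected rank $h$. It needs a cusp, and hence
does not apply to the points on compact Shimura curves which are also treated
in \cite{T}. The only ineffective step in the paper is the use of Siegel's
theorem in the proof below.
\end{remark*}

\begin{proof}
Let $\eta=\min(\eps/3,1/25)$ and $X=|D|^{1/4+\eta}$, and let $T\ge1$ be the
number of admissible integers up to $X$. We first show that
\begin{equation}\label{many}
 T\ge X|D|^{-o(1)}\qquad(|D|\to\infty)\;.
\end{equation}
This is a standard use of Burgess's bound \cite{B} (compare the appendix of
\cite{T}), which we need in the following form.\footnote{Burgess's theorem, for
an arbitrary value of his parameter $r$, is stated for cubefree moduli. The odd
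part of the conductor of a real character is squarefree, so one reduces to that
case by M\"obius inversion and by splitting the sum into residue classes
modulo~$8$.} There is a $\kappa\in(0,1)$, depending only on $\eta$, such that
\[ \sum_{n\le t}\xi(n)\ll_\eta t^{1-\kappa}\qquad
   \text{for all } t\ge Q^{1/4+\eta/4}\;. \]
For $|D|$ large this applies to all $t\ge Y:=|D|^{1/4+\eta/2}$. Partial
summation gives $\sum_{d\le Y}\xi(d)/d=L(1,\xi)+O(Y^{-\kappa})$, and we also
have $\sum_{e\le X/Y}(X/e)^{1-\kappa}\ll XY^{-\kappa}$. The function
$r(n)=\sum_{d\mid n}\xi(d)$ therefore satisfies
\begin{align*}
 \sum_{n\le X}r(n)&=\sum_{d\le Y}\xi(d)\Big\lfloor\frac Xd\Big\rfloor
   +\sum_{e\le X/Y}\ \sum_{Y<d\le X/e}\xi(d)\\
 &=X\Big(L(1,\xi)+O\big(Y^{-\kappa}+|D|^{-\eta/2}\big)\Big)\;.
\end{align*}
By Siegel's theorem $L(1,\xi)\ge|D|^{-o(1)}$, so the main term dominates. Since
$0\le r(n)\le\tau(n)$, where $\tau$ is the divisor function, there are at least
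$X|D|^{-o(1)}$ integers $n\le X$ with $r(n)\ne0$.

A prime with $\xi(p)=-1$ divides such an $n$ to an even power. Hence $n=auv^2$
with $a$ admissible and $u\mid Q$, and the number of these $n$ is at most
\[ \tau(Q)\sum_{v\ge1}\min\big(T,\,X/v^2\big)\;\le\;3\,\tau(Q)\sqrt{TX}\;, \]
as one sees by cutting the sum at $v=\sqrt{X/T}$. Comparing the two estimates
gives~\eqref{many}.

In particular $T\ge|D|^{1/4}$ for $|D|$ large. List the admissible integers up
to $X$ in decreasing order. Starting with the first, keep every $L$th one,
where $L=\lceil2N|D|^{2\eta}\rceil$. This leaves integers $a_1>\dots>a_m$ with
$m\ge T/L\ge|D|^{1/4-3\eta}$. For $|D|$ large we have
$y_1\ge|D|^{1/4-\eta}/(2N)\ge|D|^{1/5}$, and
\[ y_{i+1}-y_i=\frac{\sqrt{|D|}\,(a_i-a_{i+1})}{2Na_ia_{i+1}}
   \;\ge\;\frac{\sqrt{|D|}\,L}{2NX^2}\;\ge\;1\;.\qedhere \]
\end{proof}

A function which decays exponentially in the cusp separates the subsets of this
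chain.

\begin{cor*}
Let $\Phi:\hh\to\C^g$ satisfy $\|\Phi(z)\|\sim c\,e^{-2\pi\ell y}$ as
$y=\Im z\to\infty$, uniformly in the real part of $z$, where $c>0$ and
$\ell\ge1$. For $|D|$ large and any two different subsets $I$, $J$ of
$\{1,\dots,m\}$ we have
\begin{equation}\label{sep}
 0\;<\;\Big\|\sum_{i\in I}\Phi(z_i)-\sum_{i\in J}\Phi(z_i)\Big\|
 \;\le\;3c\,\exp\big(-2\pi|D|^{1/5}\big)\;.
\end{equation}
\end{cor*}

\begin{proof}
For $|D|$ large, the ratio of $\|\Phi(z_i)\|$ to $t_i=c\,e^{-2\pi\ell y_i}$
lies between $1/2$ and $2$ for every $i$. Let $j$ be the least index which
belongs to exactly one of $I$ and $J$. The term with index $j$ has norm between
$t_j/2$ and $2t_j$. By \eqref{chain}, the later terms contribute at most
$2t_j\sum_{n\ge1}e^{-2\pi n}<t_j/100$. Both inequalities follow.
\end{proof}

\section{Proof of Theorems \ref{T3} and \ref{T4}}\label{S3}

The upper bound for the number of subset sums is the packing argument familiar
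from Siegel's lemma. What matters is that it does not depend on the degrees of
the algebraic numbers involved.

\begin{lemma*}
Let $S$ be a finite set of $m$-tuples $s=(s_1,\dots,s_m)$ of algebraic integers
of absolute value at most $B$, and suppose that $S$ is stable under
$\Aut(\C/K)$. As $I$ runs over the subsets of $\{1,\dots,m\}$, the vector
\[ v_I=\Big(\sum_{i\in I}s_i\Big)_{s\in S}\in\C^S \]
takes at most $(2mB+1)^{2|S|}$ values.
\end{lemma*}

\begin{proof}
Suppose that $v_I\ne v_J$, and let $\alpha$ be a non-zero coordinate of
$v_I-v_J$. Since $S$ is stable, every conjugate of $\alpha$ over $K$ is also a
coordinate of $v_I-v_J$. The product of these conjugates is a non-zero integer
of the imaginary quadratic field $K$, so one of them has absolute value at
least $1$. It follows that the open polydiscs of radius $1/2$ centered at the
different values of $v_I$ are disjoint. They lie in the polydisc of radius
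$mB+1/2$ centered at $0$, and we conclude by comparing volumes.
\end{proof}

In both proofs, $z_1,\dots,z_m$ is the chain given by Theorem~\ref{T5} with
$\eps/2$ in place of $\eps$. It is then enough to obtain a lower bound
$\gg m/\log|D|$.

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $P\in A(H)$ be the image of a Heegner point, so that the group in question
is $M=\Z[G]P$. Write $\pi(z_i)=\sigma_iP$ with $\sigma_i\in G$, and put
$P_I=\sum_{i\in I}\sigma_iP$.

We first show that the $2^m$ points $P_I$ are distinct. Write
$A(\C)=\C^g/\Lambda$. As a function of $q=e^{2\pi iz}$, the parametrization is
a non-constant holomorphic map from the unit disc to $\C^g/\Lambda$ which sends
$0$ to $0$. It therefore lifts to a map
\[ \Phi(z)=c_\ell\,q^\ell+c_{\ell+1}\,q^{\ell+1}+\cdots\;,\qquad
   c_n\in\C^g,\quad c_\ell\ne0,\quad \ell\ge1\;. \]
For $I\ne J$, the vector in \eqref{sep} represents $P_I-P_J$. It is non-zero,
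and for $|D|$ large it is shorter than every non-zero vector of $\Lambda$.
Hence $P_I\ne P_J$.

Next we bound the torsion of $A(H)$, by the usual reduction at an inert prime.
Let $R$ be twice the product of the primes of bad reduction of $A$. The
character $\big(\frac{R^2D}{\cdot}\big)$ is non-principal modulo $R^2|D|$, so
it takes the value $-1$ at some prime $p\le R^2|D|$. This prime is odd, of good
reduction for $A$, inert in $K$, and prime to $D$. The prime of $K$ above it is
generated by a rational integer, and so splits completely in the ring class
field $H$. Thus $H$ embeds in the unramified quadratic extension of $\Q_p$.
Reduction is injective on torsion points when the ramification index is less
than $p-1$ \cite[Appendix]{K}, so that
\begin{equation}\label{tors}
 |A(H)_{\rm tors}|\;\le\;|A(\FF_{p^2})|\;\le\;(R^2|D|+1)^{2g}\;.
\end{equation}

Finally, let $S\subset\widehat G$ be the set of characters which occur in
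$M\otimes\C$. Each occurs once, because this module is a quotient of $\C[G]$,
and so $|S|=\rank M$. The set $S$ is stable under $\Aut(\C)$, because the
module is defined over $\Q$. Apply the lemma, with $B=1$, to the tuples
$(\chi(\sigma_1),\dots,\chi(\sigma_m))$ for $\chi\in S$. If $v_I=v_J$, then
$\sum_{i\in I}\sigma_i-\sum_{i\in J}\sigma_i$ annihilates $M\otimes\C$, and
$P_I-P_J$ is a torsion point. We obtain
\[ 2^m\;\le\;|A(H)_{\rm tors}|\cdot(2m+1)^{2\rank M}\;. \]
Together with \eqref{tors} and $|D|^{1/4-\eps/2}\le m<|D|$, this gives
$\rank M\gg m/\log|D|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Write $w=k+2j$, and let $\Phi$ be the $j$th Shimura--Maass derivative of $f$.
It is obtained by applying the operators
$\frac1{2\pi i}\frac{\partial}{\partial z}-\frac n{4\pi y}$ successively for
$n=k,k+2,\dots,w-2$, and it transforms with weight $w$ under $\Gamma_0(N)$.
Since $f=q+O(q^2)$, we have $\Phi(z)=(1+O(1/y))\,q$ as $y\to\infty$. By
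\eqref{sep}, the $2^m$ numbers $\sum_{i\in I}\Phi(z_i)$ are distinct.

For a fractional ideal $\fa$, choose a basis with $\fa=\Z\omega_1+\Z\omega_2$,
$\fa\fn=\Z\omega_1+\Z N\omega_2$ and $\omega_1/\omega_2\in\hh$, and set
\[ F(\fa)=\omega_2^{-w}\,\Phi\Big(\frac{\omega_1}{N\omega_2}\Big)\;. \]
This does not depend on the basis, and $F(\lambda\fa)=\lambda^{-w}F(\fa)$. For
$\psi\in\Psi_w$ the product $\psi F$ is therefore a function on the class
group. Let $c(\psi)$ be its mean value. Fourier inversion gives
$F(\fa)=\sum_{\psi\in\Psi_w}c(\psi)\psi(\fa)^{-1}$. For the ideal $\fa_i$
attached to $a_i$ by \eqref{ideal}, we have $F(\fa_i)=a_i^{-w}\Phi(z_i)$ and
$\psi(\fa_i)\psi(\bar\fa_i)=a_i^w$, so that
\begin{equation}\label{inv}
 \Phi(z_i)=\sum_{\psi\in\Psi_w}c(\psi)\,\psi(\bar\fa_i)\;.
\end{equation}
The $h$th power of $\bar\fa_i$ is a principal integral ideal. Hence
$\psi(\bar\fa_i)$ is an algebraic integer, of absolute value
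$a_i^{w/2}\le|D|^{w/2}$.

Let $S_f\subset\Psi_w$ be the set in the theorem, and $s_0=(k+w)/2$. We use two
known results.
\begin{itemize}
\item Waldspurger's formula, in the explicit form of
\cite[Theorem 5.4]{BDP}, states that for odd $D$ the value $L(f,\psi,s_0)$ is a
non-zero multiple of $c(\psi)^2$. (The character denoted there by $\chi_j$ is
our $\psi$.) So only the elements of $S_f$ contribute to \eqref{inv}.
\item Let $\mathcal D(s,\theta_\psi,f)$ be the Dirichlet series whose
coefficients are the products of those of $\theta_\psi$ and $f$. By Shimura
\cite[Theorem 3]{S}, for integers $s$ with $(k+w-1)/2<s<w+1$ the quotient
$\mathcal D(s,\theta_\psi,f)/(\pi^{w+1}\langle\theta_\psi,\theta_\psi\rangle)$
is algebraic, and is equivariant for the action of $\Aut(\C)$ on the two forms.
This applies to $s=s_0$, where $L(f,\psi,s)$ and $\mathcal D(s,\theta_\psi,f)$
differ by the non-zero factor $L\big(1,(\frac{N^2D}{\cdot})\big)$. So $S_f$ is
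stable under the automorphisms of $\C$ which fix $K$ and the coefficient field
$\Q_f$ of $f$.
\end{itemize}
By the second result, the smallest set $S\subset\Psi_w$ which contains $S_f$
and is stable under $\Aut(\C/K)$ has at most $[\Q_f:\Q]\,|S_f|$ elements. Apply
the lemma, with $B=|D|^{w/2}$, to the tuples
$(\psi(\bar\fa_1),\dots,\psi(\bar\fa_m))$ for $\psi\in S$. By \eqref{inv} and
the first result, the vector $v_I$ determines $\sum_{i\in I}\Phi(z_i)$, and
hence determines $I$. Therefore
\[ 2^m\;\le\;\big(2m|D|^{w/2}+1\big)^{2\,[\Q_f:\Q]\,|S_f|}\;, \]
which gives $|S_f|\gg m/\log|D|$.
\end{proof}

\end{document}
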